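# Stable equilibria of Riesz energies on spheres: optimal separation, covering and energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$ and $-2<s<d$. We prove that every local minimizer of the $N$-point Riesz $s$-energy on $\mathbb S^d$ has separation and covering radius of order $N^{-1/d}$, and energy within $O(N^{1+s/d})$ of the global minimum. For $s<d-2$ this settles the separation problem, which was open even for global minimizers. We also improve the known bounds for the spherical cap discrepancy.

## 1. Introduction

Let $S=\mathbb S^d\subset\mathbb R^{d+1}$, with normalized surface measure $\sigma$. Put $g_s(z)=|z|^{-s}/s$ for $s\neq0$, $g_0(z)=-\log|z|$, and
$$E(X)=\sum_{i\ne j}g_s(x_i-x_j),\qquad X=(x_1,\dots,x_N)\in S^N .$$
On $\mathbb S^2$, the cases $s=1,0,-1$ are Thomson's problem, the setting of Smale's seventh problem, and the problem of maximal sums of distances.

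Call $X$ **stable** if its points are distinct, it is a critical point of $E$ on $S^N$, and the Hessian there is positive semidefinite.

Every local minimizer is stable. Only distinctness for $-2<s<0$ needs comment. Moving two coincident points a distance $\tau$ in opposite directions lowers their interaction by $c\tau^{|s|}$, and raises the remaining energy by at most $O(\tau^2)$.

**Theorem.** Let $d\ge2$ and $-2<s<d$. There are $c,C>0$ and an integer $k$, depending only on $d$ and $s$, such that every stable $X$ with $N\ge2$ has the following properties.

**(a)** $|x_i-x_j|\ge cN^{-1/d}$ for $i\ne j$.

**(b)** Every point of $S$ is within $CN^{-1/d}$ of some $x_i$.

**(c)** Let $D$ be a cap of Euclidean radius $R\le 2$ with $\rho:=RN^{1/d}\ge1$. If $f$ is smooth, supported in $D$, and $|\nabla_S^jf|\le R^{-j}$ for $0\le j\le k$, then
$$\Big|\sum_i f(x_i)-N\int f\,d\sigma\Big|\le C\rho^{s}.$$

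**(d)** For the same caps,
$$|\#(X\cap D)-N\sigma(D)|\le C\begin{cases}\rho^{d-1},&s<d-1,\\ \rho^{d-1}\log(2\rho),&s=d-1,\\ \rho^{s},&s>d-1.\end{cases}$$

**(e)** $E(X)\le\min_{S^N}E+CN^{1+s/d}$.

The orders in (a) and (b) are optimal, by volume comparison. Criticality alone is not enough, as equally spaced points on a great circle show.

### Previous results and what is new

*Separation.* For global minimizers, (a) was proved by Dahlberg [D] for $s=d-1$, and by Rakhmanov, Saff and Zhou [RSZ] for $d=2$, $s=0$. It was extended to $d-2\le s<d$ in [KSS, DS, BDS].

For $0\le s<d-2$ the best bound was of order $N^{-1/(s+2)}$; see Damelin and Maymeskul [DM] and the account in [MM]. Bilyk, Kryvonos, Matzke and Saff [BKMS, §1.2] record the optimal bound in this range as open in 2026. For $d=2$, $s=-1$, Stolarsky [St] obtained order $1/N$. Part (a) gives the optimal order throughout $-2<s<d-2$, and (b) gives the matching covering bound.

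*Local minimizers.* Computations indicate that Thomson's problem has very many local minima, with nearly equal energies [C+]. I know of no earlier proof that they equidistribute. The theorem gives all of them the optimal orders of separation and covering. It also puts their excess energy at the order $N^{1+s/d}$ to which the minimum is known in general [BHS].

*Discrepancy.* For global minimizers, Marzo and Mas [MM], extending work of Wolff, bounded $\sup_D|\#(X\cap D)/N-\sigma(D)|$ by
$$CN^{-\frac{2}{d(d-s+1)}}\quad(0\le s\le d-2),\qquad CN^{-\frac{2(d-s)}{d(d-s+4)}}\quad(d-2<s<d).$$
Part (d) improves these to $CN^{-1/d}$ for $s<d-1$ and to $CN^{-(d-s)/d}$ for $s>d-1$. For $s=d-1$ it extends Götz's bound $CN^{-1/d}\log N$ [G] to all stable configurations. We do not remove that logarithm. Local laws related to (b)–(d) are known for global minimizers of Euclidean Coulomb energies [AS, Se].

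### Method

Our argument has parallels with the scheme by which Caffarelli and Vázquez [CV] identify the limits of $u_t=\nabla\cdot(u\nabla\mathcal Ku)$, where $\mathcal K$ is a Riesz potential. After rescaling, they combine two facts.

1. The entropy production $-\int u\,\Delta\mathcal Ku$ controls a norm stronger than the energy.
2. A sufficiently regular state whose force vanishes merely on its support must solve the obstacle problem, so it is the equilibrium measure.

For particles, $\int u\,\Delta\mathcal Ku$ corresponds to the trace of the Hessian, so stability can supply an analogue of the first fact. We use a weighted trace over divergence-free fields, which controls a Riesz energy of exponent $t>s$. For the second fact, their maximum principle is unavailable when $s<d-2$; our second step inverts the linearized force balance. We then repeat both steps at every scale down to $N^{-1/d}$.

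Several tools come from elsewhere. The symmetrized force identity and induction on scales are standard for Coulomb gases [AS, Se]. Riesz kernels are decomposed into Bessel kernels in [HRS]. Our divergence-free fields are spherical analogues of those in Kraichnan's model, whose action on Riesz kernels is studied in [GGM].

## 2. Local energies

Write $g=g_s$, $z=x-y$ and $\hat z=z/|z|$. Balls $B(p,R)$ are closed Euclidean balls with $p\in S$. Constants depend only on $d$, $s$ and the orders of differentiation involved. Set
$$\mu=\frac1N\sum_i\delta_{x_i},\qquad \nu=\mu-\sigma,\qquad \langle K\rangle=\iint_{x\ne y}K(x,y)\,d\nu(x)\,d\nu(y).$$

Let $\delta$ be the power of $2$ with $N^{-1/d}/2<\delta\le N^{-1/d}$. Except as integration variables, the scales $r,R,L$ are powers of $2$ in $[\delta,32]$.

Fix $t$ with $\max(0,s)<t<\min(d,s+2)$, and put
$$\theta=s+2-t\in(0,2),\qquad \beta=d-t\in(0,d-s).$$
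We choose $t$ so that $2^j\beta\ne d-s$ for every integer $j$.

Fix a smooth radial function $0\le\eta\le1$ with $\eta=1$ for $|z|\le1$ and $\eta=0$ for $|z|\ge2$. Put $\eta_{p,R}(x)=\eta((x-p)/R)$.

An *$R$-bump of order $k$* is a smooth function $f$ on $S$, supported in some $B(p,R)$, with $|\nabla_S^jf|\le R^{-j}$ for $j\le k$. It extends to a function on $\mathbb R^{d+1}$ supported in $B(p,2R)$, with the same bounds up to a constant. Define
$$a_k(R)=R^{-d}\sup\{|\nu(f)|: f\text{ is an $R$-bump of order }k\}.$$

Let $m=d+1$ and $\Phi(z)=\int_{\mathbb R^{d+1}}e^{i\xi\cdot z}(1+|\xi|^2)^{-2m}d\xi$. This Bessel kernel is radial, positive, continuous and exponentially decaying. For a finite signed measure $\lambda$ put
$$\|\lambda\|_r^2=\iint\Phi(z/r)\,d\lambda\,d\lambda=r^{d+1}\int\frac{|\hat\lambda(\xi)|^2\,d\xi}{(1+r^2|\xi|^2)^{2m}} .$$
These norms are comparable at comparable values of $r$.

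Suppose $f$ is supported in a ball of radius $O(r)$, with $|\nabla^jf|\le r^{-j}$ for $j\le2m$. Suppose $K$ is supported in $|z|\le2r$, with $|\nabla^j_{x,y}K|\le r^{-j}$ for $j\le4m$. Then
$$|\lambda(f)|\lesssim\|\lambda\|_r,\qquad \Big|\iint K\,d\lambda\,d\lambda\Big|\lesssim\|\lambda\|_r^2. \tag{1}$$
Indeed, $\lambda=(1-r^2\Delta)^mu$ with $\|u\|_2^2=cr^{-d-1}\|\lambda\|_r^2$. Integrate by parts and apply Cauchy–Schwarz or Schur's test.

Define the local $t$-energy and its rescaled supremum by
$$W(p,R)=\int_\delta^\infty\|\eta_{p,R}\nu\|_r^2\,\frac{dr}{r^{1+t}}+\iint_{0<|z|\le2\delta}\frac{\eta_{p,R}(x)\eta_{p,R}(y)}{|z|^t}\,d\mu\,d\mu,$$
$$e(R)=(\delta/R)^\beta+R^{t-2d}\sup_pW(p,R).$$
Then $\sum_r r^{-t}\|\eta_{p,R}\nu\|_r^2\lesssim W(p,R)$, and (1) gives
$$a_{2m}(R)\lesssim e(R)^{1/2},\qquad \mu(\eta_{p,R})\lesssim R^d+R^{t/2}W(p,R)^{1/2}. \tag{2}$$

**Lemma 1.** $\big\langle\eta_{p,R}(x)\eta_{p,R}(y)|z|^{-t}\big\rangle\ge cW(p,R)-C\delta^\beta R^d$.

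*Proof.* By scaling, $c|z|^{-t}=\int_0^\infty\Phi(z/r)r^{-1-t}dr$. The range $r>\delta$ contributes the first term of $W$, minus a diagonal term of size at most $C\delta^{-t}N^{-1}\mu(\eta_{p,R})$.

The range $r<\delta$ gives a nonnegative kernel. It is at least $c|z|^{-t}$ for $|z|\le2\delta$, and its $\sigma$-integral in either variable is $O(\delta^\beta)$. Expanding $\nu=\mu-\sigma$ in this part, we obtain the total lower bound $cW-C\delta^\beta\mu(\eta_{p,R})$. Now use (2), Young's inequality, and $\delta^{2\beta}R^t\le\delta^\beta R^d$. ∎

**Lemma 2.** Let $R\le16$ and $\kappa>0$. Let $K$ be supported in $B(p,R)^2$ and smooth off the diagonal, with
$$|\nabla^j_{x,y}K|\le|z|^{-t-j}(|z|/R)^\kappa\qquad(j\le4m).$$
Then $|\langle K\rangle|\lesssim R^{2d-t}e(R)$. Moreover, for every $\varepsilon>0$ and every order $l$ there is $C'=C'(\varepsilon,l,\kappa)$ such that, if $R\ge C'\delta$,
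$$|\langle K\rangle|\le R^{2d-t}\big(\varepsilon\, e(R)+C' a_l(2R)^2\big).$$

*Proof.* Put $\lambda=\eta_{p,R}\nu$ and write
$$K=K\eta(z/\delta)+\sum_{\delta<r\le2R}K\,[\eta(z/r)-\eta(2z/r)].$$
Expanding $\nu=\mu-\sigma$ bounds the contribution of the first piece by
$$C(\delta/R)^\kappa\big[W(p,R)+\delta^\beta(\mu(\eta_{p,R})+R^d)\big].$$
Use (2) and $(\delta/R)^\beta\le\min(1,e(R))$ here, and apply (1) to the other pieces. This gives
$$|\langle K\rangle|\lesssim(\delta/R)^\kappa R^{2d-t}e(R)+\sum_{\delta<r\le2R}(r/R)^\kappa r^{-t}\|\lambda\|_r^2,$$
which proves the first assertion.

Let $\tau$ be a small power of $2$, and assume $r_0=\tau^2R\ge\delta$. The first term and the terms with $r<\tau R$ total $O(\tau^\kappa R^{2d-t}e(R))$.

For $r\ge\tau R$, split the Fourier integral at $|\xi|=1/r_0$. At low frequencies, $|\hat\lambda(\xi)|\le C_\tau R^da_l(2R)$. At high frequencies, the weight defining $\|\cdot\|_r^2$ is at most $C(r_0/r)^{4m-d-1}\le C\tau$ times the weight defining $\|\cdot\|_{r_0}^2$. Hence
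$$\|\lambda\|_r^2\le C\tau\|\lambda\|_{r_0}^2+C_\tau R^{2d}a_l(2R)^2.$$
These terms total at most $C\tau W(p,R)+C_\tau R^{2d-t}a_l(2R)^2$. Take $\tau$ small. ∎

## 3. Consequences of force balance

Let $Gf(x)=\int g(x-y)f(y)\,d\sigma(y)$. On spherical harmonics of degree $\ell\ge1$, $G$ has the eigenvalue
$$\lambda_\ell(s)=c_{d,s}\frac{\Gamma(\ell+s/2)}{\Gamma(\ell+d-s/2)},\qquad c_{d,s}>0. \tag{3}$$
See [MM, §2] for $0<s<d$. The formula extends to $-2<s<d$ by analytic continuation.

Let $g^R$ be the radial function that vanishes for $|z|\ge2R$ and satisfies $\nabla g^R=\eta(z/R)\nabla g$. Let $G^R$ be the corresponding operator. We have $\int|g^R(x-y)|\,d\sigma(y)\lesssim R^{d-s}$.

For a smooth field $v$ tangent to $S$, put
$$J_v=(v(x)-v(y))\cdot\nabla g(z),\qquad J_v^R=\eta(z/R)J_v .$$
These kernels are $O(|z|^{-s})$. Criticality of $X$ says that $\iint_{x\ne y}J_v\,d\mu\,d\mu=0$. Also,
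$$\int J_v\,d\sigma(y)=-G(\operatorname{div}_Sv)(x),\qquad \int J^R_v\,d\sigma(y)=-G^R(\operatorname{div}_Sv)(x), \tag{4}$$
and both right sides have mean zero.

For a smooth radial kernel, (4) follows by integration by parts, since the potential of $\sigma$ is constant on $S$. For our kernels, replace $|z|$ by $(|z|^2+\varepsilon^2)^{1/2}$ and use dominated convergence.

Let $\Pi_x$ be the projection onto $T_xS$. The far field is
$$F_R(x)=\Pi_x\int\nabla(g-g^R)(x-y)\,d\nu(y).$$
By symmetry, $\nu$ may be replaced here by $\mu$. For $R\ge2$ we have $F_R=0$.

An *$R$-field of order $k$* is a smooth field on $\mathbb R^{d+1}$, tangent to $S$ and supported in some $B(p,2R)$, with $|\nabla^jv|\le R^{-j}$ for $j\le k$. Taking the supremum over these fields, define
$$n_k(R)=R^{s+1-2d}\sup_v|\langle J_v^R\rangle|,\qquad b_k(R)=R^{s+1-d}\max_{j\le k}R^j\|\nabla_S^jF_R\|_\infty .$$

**Lemma 3.** Let $k,l\ge1$.

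(i) There is $k'\ge k$, depending only on $k,d,s$, such that for $R\le2$,
$$a_{k'}(R)\lesssim\sum_{2R\le L\le4}\big(n_k(L)+a_k(L)b_k(L)\big).$$

(ii) There is $c>0$ such that, if $R\le1$ and $a_l(2R)\le c$, then
$$b_k(R)\lesssim n_l(R)+\sum_{2R\le L\le4}(L/R)^{d-s-2}a_l(L).$$

*Proof.* (i) Let $f$ be an $R$-bump of order $k'$ at $p$, and put
$$v=Tf:=\nabla_S\Delta_S^{-1}G^{-1}(f-\sigma(f)).$$
Criticality and (4) give
$$2\nu(f)=\langle J_v\rangle. \tag{5}$$

We use the functional calculus of [T, Ch. XII]: a symbol of order $\alpha$, applied to $(-\Delta_S+(d-1)^2/4)^{1/2}$, gives a pseudodifferential operator of order $\alpha$. By (3) and Stirling's expansion, $T$ is therefore a pseudodifferential operator of order $q=d-s-1>-d$. For $k'>d+q+k$ it follows that
$$|\nabla_S^jv(x)|\lesssim R^d(R+|x-p|)^{-d-q-j}\qquad(j\le k). \tag{6}$$
For $|x-p|\ge2R$, this follows from the standard kernel bound $|\nabla_x^jT(x,y)|\lesssim|z|^{-d-q-j}$. For $|x-p|\le2R$, work in local coordinates and integrate $|\hat f(\xi)|\lesssim R^d(1+R|\xi|)^{-k'}$ against $(1+|\xi|)^{q+j}$.

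By (6), a dyadic partition of unity about $p$ gives
$$v=C\sum_{2R\le L\le4}R^dL^{s+1-2d}v_L,$$
where each $v_L$ is a vector-valued $L$-bump of order $k$ that extends to an $L$-field of order $k$. Finally,
$$|\langle J_{v_L}\rangle|=|\langle J^L_{v_L}\rangle+2\nu(v_L\cdot F_L)|\lesssim L^{2d-s-1}\big(n_k(L)+a_k(L)b_k(L)\big).$$
Insert this in (5).

(ii) Let $\Sigma$ denote the sum in the statement. On $S\times S$,
$$\nabla(g-g^R)=\sum_{2R\le L\le2}\nabla(g^L-g^{L/2}).$$
The $L$-th piece contributes $O(L^{d-s-1-j}a_l(2L))$ to $\nabla_S^jF_R$. Hence
$$R^{s+1-d+j}\|\nabla_S^jF_R\|_\infty\lesssim\Sigma\qquad(1\le j\le k). \tag{7}$$

It remains to bound $F_R(p)$. Choose a unit vector $u$ with $u\cdot F_R(p)=|F_R(p)|$, and take $v=\eta_{p,R}(x)(u-(u\cdot x)x)$. Criticality and (4) give
$$2\mu(v\cdot F_R)=-\langle J_v^R\rangle+2\nu(G^R\operatorname{div}_Sv).$$
Since $G^R$ commutes with rotations, $G^R\operatorname{div}_Sv$ is $CR^{d-s-1}$ times a $4R$-bump of order $l$. Therefore
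$$\mu(\eta_{p,R})\big(|F_R(p)|-CR\|\nabla_SF_R\|_\infty\big)\le CR^{2d-s-1}\big(n_l(R)+a_l(4R)\big).$$
If $a_l(2R)$ is small, then $\mu(\eta_{p,R})\gtrsim R^d$. Together with (7), this proves (ii). ∎

From now on write $b=b_{4m}$ and $a=a_{(4m)'}$. For an $R$-field of order $4m$,
$$|\nabla^jJ_v^R|\lesssim R^{-1}|z|^{-s-j}\qquad(j\le 4m).$$
Lemma 2 with $\kappa=t-s$ thus gives $n_{4m}(R)\lesssim e(4R)$ for $R\le4$. With (2), Lemma 3 becomes
$$a(R)\lesssim\sum_{2R\le L\le4}\big(e(4L)+e(L)^{1/2}b(L)\big)\qquad(R\le2), \tag{8}$$
$$b(R)\lesssim e(4R)+\sum_{2R\le L\le4}(L/R)^{d-s-2}a(L)\qquad(R\le1,\ a(2R)\le c). \tag{9}$$

## 4. Consequences of stability

### Divergence-free variations

Let $v$ be a smooth real field on $\mathbb R^{d+1}$ with $\operatorname{div}v=0$ and $x\cdot v=0$. Its flow $\phi_\tau$ preserves $S$ and $\sigma$. With $w=\operatorname{div}(v\otimes v)$, put
$$H_v=\frac{d^2}{d\tau^2}\Big|_{\tau=0}g(\phi_\tau x-\phi_\tau y)=D^2g(z):(v(x)-v(y))^{\otimes2}+\nabla g(z)\cdot(w(x)-w(y)).$$
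The potential of $\sigma$ is constant and $\sigma$ is preserved, so $\int H_v\,d\sigma(y)=0$. This is justified by the same regularization as (4). Stability therefore gives
$$\langle H_v\rangle=\iint_{x\ne y}H_v\,d\mu\,d\mu\ge0. \tag{10}$$
For complex $v$, put $H_v=H_{\operatorname{Re}v}+H_{\operatorname{Im}v}$.

For each set $I$ of three coordinate indices, let $A_I(x)\xi$ be the cross product of the projections of $x$ and $\xi$ to that coordinate 3-space, viewed as a vector in $\mathbb R^{d+1}$. For every smooth $\varphi$, the field $A_I(x)\nabla\varphi$ is divergence-free and orthogonal to $x$.

We average over such fields using the measure $d\pi=|\xi|^{-d-3-\theta}d\xi$ on $\mathbb R^{d+1}$. By scaling, and then by differentiating twice,
$$\int\big(\cos(\xi\cdot z)-1+\tfrac12(\xi\cdot z)^2\big)d\pi=c_0|z|^{2+\theta}, \tag{11}$$
$$\int(1-\cos(\xi\cdot z))\,\xi\otimes\xi\,d\pi=c_1|z|^\theta(\mathrm{Id}+\theta\hat z\otimes\hat z), \tag{12}$$
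where $c_0>0$ and $c_1=(2+\theta)c_0$. Set
$$M(x,y)=\sum_IA_I(x)(\mathrm{Id}+\theta\hat z\otimes\hat z)A_I(y)^T .$$

For $j$-vectors $\alpha,\alpha'$ and an orthonormal basis $(\mathbf e_i)$, we have $\sum_i(\alpha\wedge\mathbf e_i)\cdot(\alpha'\wedge\mathbf e_i)=(d+1-j)\,\alpha\cdot\alpha'$. Thus
$$u\cdot Mu'=(d-1)(x\wedge u)\cdot(y\wedge u')+\theta\,(x\wedge\hat z\wedge u)\cdot(y\wedge\hat z\wedge u').$$
For $x,y\in S$, the bivector $x\wedge\hat z=y\wedge\hat z$ has squared norm $1-|z|^2/4$. Hence
$$\hat z\cdot M\hat z=(d-1)\Big(1-\frac{|z|^2}4\Big),\qquad \operatorname{tr}M=(d-1)\Big[d\Big(1-\frac{|z|^2}2\Big)+\theta\Big(1-\frac{|z|^2}4\Big)\Big].$$
Since $D^2g=|z|^{-s-2}((s+2)\hat z\otimes\hat z-\mathrm{Id})$, we obtain on $S\times S$
$$|z|^\theta D^2g:M=-(d-1)U,\qquad U:=(d-t)|z|^{-t}-\frac{2d-t}4|z|^{2-t}. \tag{13}$$

### The global inequality

**Proposition 4.** Every stable configuration satisfies $\sum_{i\ne j}U(x_i-x_j)\le0$. Along any sequence of stable configurations with $N\to\infty$, the measures $\mu$ converge weakly to $\sigma$.

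*Proof.* Take $v=A_I(x)\nabla e^{i\xi\cdot x}=ie^{i\xi\cdot x}\Omega x$, where $\Omega x=A_I(x)\xi$ is an infinitesimal rotation. We have $\operatorname{Re}(v\otimes\bar v)=\Omega x\otimes\Omega x$, and rotations have $H=0$. Subtracting the formula for the rotation gives
$$H_v=2(1-\cos(\xi\cdot z))\,D^2g:(\Omega x\otimes\Omega y).$$
Sum over $I$ and integrate against $\pi$. By (12) and (13), the result is $-2c_1(d-1)U$. Now (10) gives the inequality.

For each $h>0$, it follows that $\iint\min(U,h)\,d\mu\,d\mu\le h/N$, where $U=+\infty$ on the diagonal. So any weak limit $\mu_*$ satisfies $\iint U\,d\mu_*\,d\mu_*\le0$. In particular, $\mu_*$ has finite $t$-energy.

Direct differentiation gives $U=-\Delta_Sg_{t-2}$. This also holds distributionally, because $-2<t-2<d-2$. With $P_\ell$ the projection onto harmonics of degree $\ell$, we get
$$\iint U\,d\mu_*\,d\mu_*=\sum_{\ell\ge1}\ell(\ell+d-1)\lambda_\ell(t-2)\|P_\ell\mu_*\|_2^2 .$$
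Here we used the usual expansion of a finite Riesz energy for each of the two terms of $U$. By (3), all the coefficients are positive, so $\mu_*=\sigma$. ∎

The inequality holds for every $t$ in the stated interval. For Thomson's problem, letting $t\downarrow1$ gives an explicit bound for all stable configurations:
$$\sum_{i\ne j}|x_i-x_j|^{-1}\le\frac34\sum_{i\ne j}|x_i-x_j|\le N^2 .$$

### The local inequality

**Proposition 5.** For $C\delta\le R\le1$,
$$e(R)\le C(\delta/R)^\beta+\tfrac14e(16R)+Ca(32R)^2+Cb(4R)\,e(2R)^{1/2}. \tag{14}$$

*Proof.* Fix $p$, and put $\chi=\eta_{p,R}$ and $v_{I,\xi}=A_I(x)\nabla(\chi e^{i\xi\cdot x})$. Define
$$H=\sum_I\int_{|\xi|\ge1/R}H_{v_{I,\xi}}\,d\pi .$$
On $S\times S$ the integrand is bounded by
$$C_R|\xi|^2\big(|z|^{-s-2}\min(1,|\xi||z|)^2+|z|^{-s}\big),$$
whose integral is at most $C_R|z|^{-t}$. Fubini's theorem and (10) give $\langle H\rangle\ge0$.

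By (11),
$$\Psi(z):=\int_{|\xi|\ge1/R}\cos(\xi\cdot z)\,d\pi=c_0|z|^{2+\theta}+R^{2+\theta}\Psi_0(z/R),$$
where $\Psi_0$ is smooth and independent of $R$. The covariance of our fields is
$$Q(x,y)=\sum_IA_I(x)\,\nabla_x\nabla_y^T\big[\chi(x)\chi(y)\Psi(z)\big]\,A_I(y)^T .$$
It is supported in $B(p,2R)^2$. With $w=\operatorname{div}[Q(x,x)]$,
$$H=D^2g:\big[Q(x,x)+Q(y,y)-Q(x,y)-Q(y,x)\big]+\nabla g\cdot(w(x)-w(y)). \tag{15}$$
Split $H=H^{\rm near}+H^{\rm far}$ by writing $g=g^{4R}+\tilde g$ in (15).

*The near part.* It is supported in $B(p,16R)^2$. Write $Q=Q^0+Q^1$, where $Q^0$ comes from $\Psi_0$ and $Q^1$ from $c_0|z|^{2+\theta}$. In the estimates that follow, each derivative of an error term costs at most a factor $C/|z|$.

We have $|\nabla^jQ^0|\lesssim R^{\theta-j}$, and $Q^1$ vanishes on the diagonal. The bracket in (15) is a mixed second difference, so for $Q^0$ it is $O(R^{\theta-2}|z|^2)$. Also $w(x)-w(y)=O(R^{\theta-2}|z|)$. Together these terms contribute
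$$O(R^{\theta-2}|z|^{-s})=O\big(|z|^{-t}(|z|/R)^{2-\theta}\big).$$

Next,
$$Q^1=-c_1\chi(x)\chi(y)|z|^\theta M+O(R^{-1}|z|^{1+\theta}),$$
and $D^2g^{4R}=D^2g$ on the support of $Q^1$. By (13), on $S\times S$,
$$H^{\rm near}=-2c_1(d-1)(d-t)\,\chi(x)\chi(y)|z|^{-t}+K .$$
A fixed multiple of $K$ satisfies the hypotheses of Lemma 2 at scale $16R$, with $\kappa=\min(1,2-\theta)$.

*The far part.* Since $D^2\tilde g(z)$ vanishes on the support of $Q(x,y)$, we have $H^{\rm far}=h(x,y)+h(y,x)$, where
$$h(x,y)=\operatorname{div}_x\big(Q(x,x)\nabla\tilde g(z)\big).$$
The matrix $Q(x,x)$ is symmetric and annihilates $x$, for every $x\in\mathbb R^{d+1}$. So the field in parentheses is tangent to all spheres about the origin, and its divergence on $S$ equals its surface divergence. Therefore
$$\langle H^{\rm far}\rangle=2\nu\big(\operatorname{div}_S(Q(x,x)F_{4R})\big).$$
The test function is $CR^{d-t}b(4R)$ times a $2R$-bump of order $2m$. By (2),
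$$|\langle H^{\rm far}\rangle|\lesssim R^{2d-t}b(4R)\,e(2R)^{1/2}.$$

Now combine $\langle H\rangle\ge0$ with Lemma 1, and with Lemma 2 for a small fixed $\varepsilon$. Taking the supremum over $p$ gives (14). ∎

## 5. Induction on scales and separation

For bounded $N$, Proposition 4 bounds $\sum_{i\ne j}|x_i-x_j|^{-t}$. This gives (a), and the rest of the theorem follows by enlarging $C$. So assume $N$ is large.

**The largest scales.** Since $\int U(x-y)\,d\sigma(y)=0$, Proposition 4 gives $\langle U\rangle\le0$. Apply Lemma 1 with $R=4$, and Lemma 2 to $\eta_{p,2}(x)\eta_{p,2}(y)|z|^{2-t}$. We get
$$e(4)\le C\delta^\beta+\tfrac12e(4)+Ca(8)^2 .$$
The values of $e$ at the scales $2,\dots,32$ are comparable, and so are the values of $a$. Since $b(4)=0$, (8) gives $a(8)\lesssim e(4)$.

By Proposition 4 and the Arzelà–Ascoli theorem, $a(8)\to0$ as $N\to\infty$, uniformly over stable configurations. We can therefore absorb $Ca(8)^2$ into the left side, and obtain
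$$e(R)+a(R)\lesssim\delta^\beta,\qquad b(R)=0\qquad(2\le R\le32). \tag{16}$$

**The induction.** Put $\omega_R=M_0(\delta/R)^\beta$. We choose constants $C_1,C_2,M_0,\Lambda$ so that
$$e(R)\le\omega_R,\qquad a(R)\le C_1\omega_R,\qquad b(R)\le C_2\omega_R\qquad(R\ge\Lambda\delta). \tag{17}$$

Let $\Lambda\delta\le R\le1$, and suppose (17) holds at all scales at least $2R$. Only such scales occur on the right sides of (8), (9) and (14). The sums are bounded by convergent geometric series, since $\beta>0$ and $d-s-2-\beta=-\theta<0$. If $\Lambda$ is large and $C_1\omega_R$ is small, we get
$$a(R)\le C_0\omega_R\big(1+C_2\omega_R^{1/2}\big),\qquad b(R)\le C_0(1+C_1)\omega_R,$$
$$e(R)\le\omega_R\Big(\frac{C_0}{M_0}+\frac14+C_0C_1^2\omega_R+C_0C_2\omega_R^{1/2}\Big).$$
Here $C_0\ge1$ is independent of the four constants.

Take $C_1=2C_0$ and $C_2=C_0(1+C_1)$. Take $M_0\ge4C_0$ so large that (16) implies (17) for $R\ge2$. Finally, take $\Lambda$ to be a power of $2$ so large that $\omega_R\le M_0\Lambda^{-\beta}$ is as small as these inequalities require. The induction closes, which proves (17).

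**Proof of (a).** Use (17) with $R=\Lambda\delta$. If $0<|x_i-x_j|\le\delta$, then
$$N^{-2}|x_i-x_j|^{-t}\le W(x_i,\Lambda\delta)\lesssim\delta^{2d-t}.$$
Hence $|x_i-x_j|\gtrsim\delta$. ∎

## 6. Proofs of (b)–(e)

**Proof of (c).** Call $\gamma\in[\beta,d-s]$ *admissible* if there is an order $k$ such that $a_k(R)\lesssim(\delta/R)^\gamma$ at all scales, uniformly over stable configurations. For $R\lesssim\delta$ this bound is automatic by (a). Thus (17) shows that $\beta$ is admissible.

Suppose $\gamma$ is admissible with order $k\ge1$, and $2\gamma\ne d-s$. We show that $\gamma'=\min(2\gamma,d-s)$ is admissible.

Let $r\le R\le4$. Let $K$ be a smooth kernel on $S\times S$, supported in $B(p,4R)^2\cap\{|z|\le2r\}$, with $|\nabla^jK|\le r^{-j}$ for $j\le2k$. Then
$$\Big|\iint K\,d\nu\,d\nu\Big|\lesssim R^dr^d(\delta/r)^{2\gamma}. \tag{18}$$
To see this, partition smoothly in $x$ into $O((R/r)^d)$ pieces of size $r$. For each piece, apply the bump bound in $y$ to all $x$-derivatives of order at most $k$. Then apply the bump bound in $x$.

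For an $R$-field $v$ of order $2k$, write
$$J_v^R=J_v^\delta+\sum_{\delta<r\le R}(J_v^r-J_v^{r/2}).$$
Separation gives $|\langle J_v^\delta\rangle|\lesssim R^{d-1}\delta^{d-s}$. Each other term is $CR^{-1}r^{-s}$ times a kernel as in (18). Hence
$$n_{2k}(R)\lesssim(\delta/R)^{d-s}+\sum_{\delta<r\le R}(r/R)^{d-s}(\delta/r)^{2\gamma}\lesssim(\delta/R)^{\gamma'} .$$
Since $\gamma>d-s-2$, Lemma 3(ii) gives $b_{2k}(R)\lesssim(\delta/R)^\gamma$ for $R\ge C\delta$. Lemma 3(i) then shows that $\gamma'$ is admissible.

By our choice of $t$, finitely many steps starting from $\beta$ reach $d-s$. So, for some $k$,
$$a_k(R)\lesssim(\delta/R)^{d-s}. \tag{19}$$
Multiplying by $NR^d$ gives (c). A general radius is rounded up to a power of $2$. ∎

**Proof of (b).** By (19),
$$\mu(\eta_{p,R})\ge R^d\big(c-C(\delta/R)^{d-s}\big).$$
This is positive once $R/\delta$ is a sufficiently large constant. ∎

**Proof of (d).** Round $R$ up to a power of $2$. Let $f_r$ be the spherical convolution of $1_D$ with the normalized kernel $\eta(z/r)$, and write
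$$1_D=(1_D-f_\delta)+\sum_{\delta\le r<R}(f_r-f_{2r})+f_R .$$
The first term is bounded and supported within $2\delta$ of $\partial D$. By (a), its $\nu$-integral is $O(R^{d-1}\delta)$.

Each $f_r-f_{2r}$ is a sum of $O((R/r)^{d-1})$ bounded multiples of $r$-bumps, and $f_R$ is a bounded multiple of a $4R$-bump. By (19),
$$|\nu(D)|\lesssim R^{d-1}\sum_{\delta\le r\le R}r\,(\delta/r)^{d-s}.$$
Summing and multiplying by $N$ gives the three cases. ∎

**Proof of (e).** Let $I_s=\iint g\,d\sigma\,d\sigma$. Since the potential of $\sigma$ is constant, $E(X)=N^2I_s+N^2\langle g\rangle$.

The function $\bar g=g-g^\delta$ is smooth, and is constant near $0$. We have
$$\langle g\rangle=\langle g^\delta\rangle+\iint\bar g\,d\nu\,d\nu-\frac{\bar g(0)}N .$$
The first term is $O(\delta^{d-s})$ by (a).

For $|z|\le2$, $\bar g$ equals a constant plus $\sum_{\delta<r\le2}(g^r-g^{r/2})$. By (18) with $\gamma=d-s$, the second term is therefore
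$$O\Big(\sum_{r>\delta}r^{d-s}(\delta/r)^{2(d-s)}\Big)=O(\delta^{d-s}).$$

Finally, $\bar g(0)=O(\delta^{-s})$ if $s\ne0$, and $\bar g(0)=-\log\delta+O(1)$ if $s=0$. So every stable $X$ satisfies
$$E(X)=\begin{cases}I_sN^2+O(N^{1+s/d}),&s\ne0,\\[2pt] I_0N^2-\frac1dN\log N+O(N),&s=0.\end{cases}$$
A global minimizer is stable, so it satisfies the same expansion. Subtracting proves (e). ∎

## References

- [AS] S. Armstrong, S. Serfaty, *Local laws and rigidity for Coulomb gases at any temperature*, Ann. Probab. 49 (2021).
- [BDS] J. Brauchart, P. Dragnev, E. Saff, *Riesz external field problems on the hypersphere and optimal point separation*, Potential Anal. 41 (2014).
- [BHS] S. Borodachov, D. Hardin, E. Saff, *Discrete Energy on Rectifiable Sets*, Springer, 2019.
- [BKMS] D. Bilyk, L. Kryvonos, R. Matzke, E. Saff, *Energy, polarization, and separation of greedy sequences for Riesz and Green kernels*, arXiv:2604.14326.
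- [C+] M. Calef et al., *Observed asymptotic differences in energies of stable and minimal point configurations on $\mathbb S^2$ and the role of defects*, arXiv:1307.0409.
- [CV] L. Caffarelli, J. L. Vázquez, *Asymptotic behaviour of a porous medium equation with fractional diffusion*, arXiv:1004.1096.
- [D] B. Dahlberg, *On the distribution of Fekete points*, Duke Math. J. 45 (1978).
- [DM] S. Damelin, V. Maymeskul, *On point energies, separation radius and mesh norm for $s$-extremal configurations on compact sets in $\mathbb R^n$*, J. Complexity 21 (2005).
- [DS] P. Dragnev, E. Saff, *Riesz spherical potentials with external fields and minimal energy points separation*, Potential Anal. 26 (2007).
- [G] M. Götz, *On the distribution of weighted extremal points on a surface in $\mathbb R^d$, $d\ge3$*, Potential Anal. 13 (2000).
- [GGM] L. Galeati, F. Grotto, M. Maurelli, *Anomalous regularization in Kraichnan's passive scalar model*, preprint, 2024.
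- [HRS] E. Hess-Childs, M. Rosenzweig, S. Serfaty, *A sharp commutator estimate for all Riesz modulated energies*, preprint, 2025.
- [KSS] A. Kuijlaars, E. Saff, X. Sun, *On separation of minimal Riesz energy points on spheres in Euclidean spaces*, J. Comput. Appl. Math. 199 (2007).
- [MM] J. Marzo, A. Mas, *Discrepancy of minimal Riesz energy points*, arXiv:1907.04814.
- [RSZ] E. Rakhmanov, E. Saff, Y. Zhou, *Electrons on the sphere*, in Computational Methods and Function Theory 1994, World Scientific, 1995.
- [Se] S. Serfaty, *Lectures on Coulomb and Riesz gases*, arXiv:2407.21194.
- [St] K. Stolarsky, *Spherical distributions of $N$ points with maximal distance sums are well spaced*, Proc. Amer. Math. Soc. 48 (1975).
- [T] M. Taylor, *Pseudodifferential Operators*, Princeton University Press, 1981.
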